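\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\V}{V}
\DeclareMathOperator{\Su}{S}
\DeclareMathOperator{\TS}{TS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{The Hodge--Riemann relations for mixed volumes of arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
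The Alexandrov--Fenchel inequality is the first in a sequence of quadratic inequalities for mixed volumes, the Hodge--Riemann relations. McMullen proved these for strongly isomorphic simple polytopes, and Bernig, Kotrbat\'y and Wannerer proved them for bodies of class $C^\infty_+$. Unlike the Alexandrov--Fenchel inequality they do not survive a passage to the limit, and van Handel showed that they are false for general convex bodies. We determine the cause of this failure. It lies in a single body, the one that defines primitivity. If this body has interior points, then the relations hold in all degrees, with all other bodies arbitrary, if and only if its normal cones have dimension at most three. In particular, they hold whenever this one body is smooth. If it has a ball as a summand, we also obtain the equality cases, and from them a hard Lefschetz theorem for non-smooth bodies. The proofs use an $L^2$ Hodge theory whose estimates do not depend on the curvatures of the bodies.
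\end{abstract}

\paragraph{\small MSC-classes 2020.}{\small 52A39, 52A40, 52A20, 58A14}
\paragraph{\small Keywords.}{\small Mixed volume, Alexandrov--Fenchel inequality, Hodge--Riemann relations, hard Lefschetz theorem, normal cone, touching space}

\section{Introduction}\label{sec:1}

Let $\K^n$ be the set of convex bodies in $\R^n$, $n\ge2$, and let $B$ be the unit ball. The mixed volume $\V(K_1,\dots,K_n)$ is the symmetric functional on $(\K^n)^n$ that is Minkowski linear in each argument and equals the volume on the diagonal. Its central property is the Alexandrov--Fenchel inequality
\begin{equation}\tag{AFI}
\V(K,L,\bC)^2\ge \V(K,K,\bC)\,\V(L,L,\bC),\qquad \bC=(C_1,\dots,C_{n-2}).
\end{equation}
It holds for all convex bodies, and their singularities show up only in the equality cases. Schneider conjectured that these cases are governed by the touching cones of the $C_i$, through the support of a mixed area measure \cite[Sect.~7.6]{Sch}. Under a dimensionality assumption this was confirmed by Shenfeld and van Handel \cite{SvH} for polytopes, zonoids and smooth bodies, and by Hug and Reichert \cite{HR1,HR2} for polyoids. For general bodies, van Handel and Wang \cite{vHW} studied the support, and Xiong and Zou \cite{XZ} recently described the equality cases in terms of it.

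For the higher analogues of (AFI) the role of singularities is much less understood, since here the inequalities themselves are in question. To state them, we regard convex bodies as commuting variables. A \emph{polynomial of degree $k$} is a finite formal sum
\[
x=\sum_i x_i\,K_{i1}\cdots K_{ik},\qquad x_i\in\R,\ K_{ij}\in\K^n .
\]
We extend $\V$ linearly to polynomials of degree $n$. We write $x\equiv0$ if $\V(xz)=0$ for all polynomials $z$ of degree $n-k$, that is, if the valuation $K\mapsto\V(xK^{n-k})$ vanishes. A tuple of bodies is identified with the product of its entries. For $1\le k\le n/2$, a tuple $\bC=(C_1,\dots,C_{n-2k})$ and a body $M$, the \emph{Hodge--Riemann relation} is the implication
\begin{equation}\tag{HR}
x\,\bC M\equiv0\quad\Longrightarrow\quad(-1)^k\,\V(x^2\bC)\ge0 .
\end{equation}
A polynomial satisfying the hypothesis is called \emph{primitive}. The choice $k=1$, $M=L$ and $x=K-aL$, with suitable $a$, gives (AFI).

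\begin{theorem*}[McMullen \cite{McM}; Bernig, Kotrbat\'y and Wannerer \cite{BKW}]
Suppose that all bodies occurring in $x$, $\bC$ and $M$ are strongly isomorphic simple polytopes, or that all are of class $C^\infty_+$. Then {\rm (HR)} holds, with equality if and only if $x\equiv0$.
\end{theorem*}

The second case comes from the proof of a conjecture of Kotrbat\'y \cite{Kot}. It remains true if the bodies in $x$ merely have support functions of class $C^{1,1}$ \cite{BKW}. For $k\ge2$, primitivity consists of infinitely many linear conditions, and these are destroyed by approximation. Indeed, van Handel \cite{vH} found an example in which (HR) fails for $k=2$, and he pointed to the restriction to special bodies as a puzzling feature of the theory. This raises the question for which convex bodies (HR) is true (see also \cite[Sect.~1.1]{BKW}).

Our main result shows that no assumption on $x$ or $\bC$ is needed, and it gives the exact condition on $M$.

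\begin{theorem}\label{thm:main}
For a convex body $M\subset\R^n$ with interior points, the following are equivalent.
\begin{enumerate}[{\rm (a)}]
\item {\rm (HR)} holds for all $1\le k\le n/2$, all $(n-2k)$-tuples $\bC$ of convex bodies and all polynomials $x$ of degree $k$.
\item Every normal cone of $M$ has dimension at most $3$.
\end{enumerate}
\end{theorem}

In terms of the touching spaces of \cite{HR2}, condition (b) says that $\dim\TS(M,u)\ge n-3$ for all unit vectors $u$. It holds for every smooth body (one supporting hyperplane at each boundary point), and hence for most bodies in the sense of Baire category. The implication (b)$\Rightarrow$(a) is new already for $M=B$.

If $M$ has a ball of positive radius as a summand, we can also decide when equality holds.

\begin{theorem}\label{thm:eq}
Let $M$ have a ball as a summand, and let $x$ and $\bC$ be arbitrary with $x\,\bC M\equiv0$. Then equality holds in {\rm (HR)} if and only if $x\,\bC\equiv0$.
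\end{theorem}

For $k=1$ this is the classical criterion for equality in (AFI) by proportional mixed area measures. The next result is a hard Lefschetz theorem in the form of a cancellation law.

\begin{theorem}\label{thm:HL}
Let $x$ be a polynomial of degree $k\ge1$, and let $C_1,\dots,C_m\in\K^n$, where $1\le m\le n-2k$. If $C_1$ has a ball as a summand, then
\[
x\,C_1C_2\cdots C_m\equiv0\quad\Longrightarrow\quad x\,C_2\cdots C_m\equiv0 .
\]
In particular, if $M,C_1,\dots,C_{n-2k}$ all have balls as summands, then equality holds in {\rm (HR)} only for $x\equiv0$.
\end{theorem}

Theorem \ref{thm:eq} does not extend to all bodies satisfying (b); see Example \ref{ex:eq}. We do not know whether it extends to all smooth bodies. For $k\ge2$ and general $\bC$ we also leave open a geometric description of the condition $x\,\bC\equiv0$.

The proof shows that a primitive polynomial is almost primitive for suitable bodies of class $C^\infty_+$, where the error is measured in a Hodge norm. These norms are constructed in Section \ref{sec:3}, from Gromov's K\"ahler metrics associated with convex bodies \cite{Gro} and Xu Wang's Hodge theory relative to a product of K\"ahler forms \cite{Wang}. In Section \ref{sec:4} we prove that a relation $z\equiv0$ between arbitrary bodies holds approximately, in the Hodge norm, for nearby bodies. Section \ref{sec:5} contains a monotonicity lemma, which takes care of the tuple $\bC$. It is a counterpart of Schmid's norm estimate for invariant classes \cite{Schmid} and of the descent lemma in \cite{Cat}, both of which are finite-dimensional results. The normal cones enter in Section \ref{sec:6}. There $M$ is replaced by $N+tM$, where $N$ has all other bodies as summands, and we follow harmonic forms as $t\to\infty$. The role of condition (b) resembles that of semismallness in the work of de Cataldo and Migliorini \cite{dCM}; see \cite{Hu} for recent results on nef classes in that setting. The pieces are assembled in Section \ref{sec:7}.

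\section{Preparations}\label{sec:2}

We refer to \cite{Sch} for support functions $h_K$, mixed area measures $\Su$ and normal cones. A body is called \emph{regular} if it is of class $C^\infty_+$, that is, if its boundary is $C^\infty$ with positive curvature. Regular bodies are dense in $\K^n$ and closed under addition. For regular $K,L$ we write $K\preceq L$ if $L=K+K'$ with $K'$ regular. One always has $\eps K\preceq L$ for small $\eps>0$. The symbol $\asymp$ means that two quantities, or two quadratic forms, are bounded by constant multiples of each other.

\subsection{Laplace transforms}

For a convex body $K$ with interior points, let
\[
F_K(p)=\log\frac1{\operatorname{vol}K}\int_K e^{\langle p,y\rangle}\,dy,\qquad p\in\R^n .
\]
This is the Legendre dual of the entropic barrier \cite{BE}. Its derivatives at $p$ are the cumulants of the log-concave probability measure $\mu_p$ on $K$ with density proportional to $e^{\langle p,y\rangle}$. We put
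\[
\tau=\nabla^2|p|,\qquad g_0=(1+|p|)^{-2}\big(I+|p|^2\tau\big).
\]
The metric $g_0$ on $\R^n$ is complete and has finite volume.

\begin{lemma}\label{lem:F}
Let $K$ have diameter at most $d$ and contain a ball of radius $r$.
\begin{enumerate}[{\rm (a)}]
\item $0\le h_K-F_K\le1+n\log(2+d|p|)$.
\item $0<\nabla^2F_K\le d^2I$ and $\nabla^2F_K(p)(p,p)\le n$.
\item $|\nabla^jF_K(\xi,\dots,\xi)|\le c_j\,\nabla^2F_K(\xi,\xi)^{j/2}$ for $j\ge3$.
\item $\nabla^2F_K\ge c(n,r,d)\,(1+|p|)^{-2}I$.
\item If $K$ is regular, then $\nabla^2F_K\asymp g_0$, with constants depending on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), integrate over the copy of $K$ that is shrunk by the factor $(2+d|p|)^{-1}$ towards a maximum point of $\langle p,\cdot\rangle$. The Hessian is the covariance matrix of $\mu_p$. The last bound in (b) is the fact that the logarithm of a log-concave density on $\R^n$ has variance at most $n$ \cite{FMW}. Assertion (c) follows from the equivalence of moments of log-concave random variables.

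For (d), let $rB\subseteq K$, $|\xi|=1$ and $s=(2+|p|)^{-1}$. The images of $\mu_p$ under the two maps $y\mapsto(1-s)y\pm sr\xi$ are at most $2^ne^{2d}\mu_p$. Under their average, $\langle\xi,\cdot\rangle$ has variance at least $s^2r^2$. This gives (d).

For (e), take the boundary point with normal $p$ as origin, and dilate by $|p|^{1/2}$ in $p^\perp$ and by $|p|$ in direction $p$. As $|p|\to\infty$, the image of $\mu_p$ converges with its moments, uniformly in $p/|p|$, to an exponential measure on the solid osculating paraboloid. The limit has nondegenerate covariance.
\end{proof}

Property (c) passes to sums $F=\sum_iF_{K_i}$. By \cite[Thm.~2.1.1]{NN} it implies \emph{bounded geometry}: in linear coordinates in which $\nabla^2F(p_0)=I$, we have $\frac12I\le\nabla^2F\le2I$ on a ball of a universal radius $r_0$ about $p_0$, and all higher derivatives of $F$ are universally bounded there.

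The next lemma is the only place where condition (b) of Theorem \ref{thm:main} is used.

\begin{lemma}\label{lem:cones}
Let $M$ have interior points and normal cones of dimension at most $3$. Then all eigenvalues of $|p|^2\nabla^2F_M(p)$, except possibly the three smallest, tend to infinity as $|p|\to\infty$.
\end{lemma}

\begin{proof}
Otherwise there are points $p_j$ with $|p_j|\to\infty$ and four-dimensional subspaces $W_j$ on which $|p_j|^2\nabla^2F_M(p_j)$ stays bounded. We may assume that $p_j/|p_j|\to u$ and $W_j\to W$. By bounded geometry there is $\eps>0$ such that
\[
F_M(p_j+\xi)+F_M(p_j-\xi)-2F_M(p_j)\le2r_0^2\qquad\text{for }\xi\in W_j,\ |\xi|\le\eps|p_j| .
\]
Dividing by $|p_j|$ and using Lemma \ref{lem:F}(a), we get $h_M(u+\xi)+h_M(u-\xi)=2h_M(u)$ for $\xi\in W$, $|\xi|\le\eps$. Hence a point of $M$ with normal $u$ has all these vectors $u+\xi$ as normals, a contradiction.
\end{proof}

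\subsection{Mixed linear algebra}

Let $\E=\bigoplus\E^{a,b}$ be the complex exterior algebra on $dz_1,\dots,dz_n,d\bar z_1,\dots,d\bar z_n$. A real symmetric matrix $\sigma$ is identified with the form $i\sum\sigma_{jl}\,dz_j\wedge d\bar z_l$, and also with multiplication by this form. Wedge signs are omitted. Forms of top degree are identified with numbers in such a way that $\sigma^n=\det\sigma$.

Let $\omega,\theta_1,\dots,\theta_m$ be positive definite, and put
\[
\Omega=\theta_1\cdots\theta_m,\qquad w=n-m,\qquad \E_\Omega=\E/\{\alpha:\alpha\Omega=0\}.
\]
Timorin's theorem \cite{Tim} says the following. In degrees $j\le w$ we have $\E_\Omega=\E$, and $\omega^{w-j}$ maps the part of degree $j$ of $\E_\Omega$ bijectively onto the part of degree $2w-j$. Thus $\E_\Omega$ has a Lefschetz decomposition. For $\pi\in\E^{a,b}$ of degree $j\le w$ which is primitive, that is, $\pi\omega^{w-j+1}\Omega=0$, let
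\[
*(\omega^l\pi)=(-1)^{j(j+1)/2}\,i^{a-b}\,\frac{l!}{(w-j-l)!}\,\omega^{w-j-l}\pi .
\]
Then $\langle\alpha,\beta\rangle=\alpha\,(*\bar\beta)\,\Omega$ is a positive definite Hermitian product on $\E_\Omega$. We write $|\cdot|$ for its norm and $\Lambda$ for the adjoint of $\omega$. In degree $j$ one has $[\omega,\Lambda]=j-w$.

By a \emph{form on $\R^n$} we mean a function with values in $\E$. We put $\partial=\sum dz_j\,\partial/\partial p_j$, $\db=\sum d\bar z_j\,\partial/\partial p_j$ and $d=\partial+\db$, so that $\nabla^2G=i\partial\db G$. Up to a constant factor, these are the usual operators on torus invariant forms on $(\mathbb C^*)^n$. If $\omega$ and the $\theta_i$ are Hessians, then the operators act on sections of $\E_\Omega$. Their formal adjoints for the product $(\alpha,\beta)=\int\langle\alpha,\beta\rangle\,dp$ satisfy the K\"ahler identities
\begin{equation}\label{eq:kaehler}
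[\Lambda,\partial]=i\db^*,\qquad[\Lambda,\db]=-i\partial^* ;
\end{equation}
see \cite{Wang}. Indeed, $d^*=-*d\,*$ because $\Omega$ is closed, and the proof in \cite[Prop.~3.1.12]{Huy} uses only this, the formula for $*$ and $d\omega=0$. Hence $\Delta=(d+d^*)^2$ equals $2(\partial+\partial^*)^2$ and $2(\db+\db^*)^2$. It preserves types and commutes with $\omega$ and $\Lambda$.

The point of the next two lemmas is that the constants do not depend on $\Omega$. We will need the exact constant in Lemma \ref{lem:Y}(b).

\begin{lemma}\label{lem:Y}
Let $\sigma$ be a real symmetric matrix, and let $Y_\sigma=[\sigma,\Lambda]$.
\begin{enumerate}[{\rm (a)}]
\item $Y_\sigma$ is self-adjoint. If $\omega$ is replaced by $\omega+s\sigma$ while $\Omega$ is fixed, then the derivative of $|\alpha|^2$ at $s=0$ is $-\langle Y_\sigma\alpha,\alpha\rangle$.
\item If $\sigma\ge0$, then $\sigma$ and $Y_\sigma$ have operator norm at most $\tr_\omega\sigma=\tr(\omega^{-1}\sigma)$.
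\item For a real covector $\xi$, multiplication by $\sum\xi_j\,dz_j$ or by its conjugate has norm at most $c_n|\xi|_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e,\bar e$ be the two operators in (c), and let $A=ie\bar e$. The symbols of \eqref{eq:kaehler} give $[\Lambda,e]=-i\bar e^*$ and $[\Lambda,\bar e]=ie^*$, so that
\begin{equation}\label{eq:YA}
Y_A=ee^*-\bar e^*\bar e .
\end{equation}
By linearity, every $Y_\sigma$ is self-adjoint. It is also real, preserves types, is skew for the bilinear pairing $\alpha\beta\Omega$, and satisfies $[Y_\sigma,\omega]=2\sigma$. Thus $\exp(sY_\sigma/2)$ carries the structure defined by $\omega$ to the one defined by $\omega+s\sigma$, up to $O(s^2)$. This proves (a). It also shows that $\Lambda$ has derivative $\frac12[Y_\sigma,\Lambda]=-\sigma^*$.

For (b) we diagonalize, and may assume that $\sigma=A$ with $|\xi|_\omega=1$. Write $Y=Y_A$. Commuting the relation $A^2=0$ once and twice with $\Lambda$ gives
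\[
AY=-YA,\qquad Y^2=AA^*+A^*A .
\]
Let $Y\alpha=\lambda\alpha$ with $\lambda>0$. Then $YA\alpha=-\lambda A\alpha$, whereas $\langle YA\alpha,A\alpha\rangle\ge0$ by \eqref{eq:YA}, since $\bar eA=0$. Hence $A\alpha=0$ and $|A^*\alpha|=\lambda|\alpha|$. In the same way, an eigenvector with negative eigenvalue is annihilated by $A^*$, and so $A$ maps it to an eigenvector with the opposite eigenvalue. Thus $\|Y\|$ is the largest eigenvalue $\lambda$ of $Y$.

Along $\omega+sA$ we have $Y'=-[A,A^*]$, so that $\langle Y'\alpha,\alpha\rangle=-\lambda^2|\alpha|^2$ on the top eigenspace. If $\lambda(0)>0$, it follows that $\lambda'=-\lambda^2$, that is, $1/\lambda(s)=1/\lambda(0)+s$. Since $\omega+sA$ is positive definite for all $s>-1$, we must have $\lambda(0)\le1$. Hence $\|A\|\le\|Y\|\le1$.

Finally, (c) follows from (b) and \eqref{eq:YA} by induction on the degree, because $e$ and $\bar e$ have the same norm in each degree.
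\end{proof}

For $\xi\in\R^n$, let $\iota_\xi$ be the contraction of $\E$ with $\sum\xi_j\,\partial/\partial z_j$, and let $\bar\iota_\xi$ be its conjugate.

\begin{lemma}\label{lem:iota}
For $b\ge1$ there is $\eps_0=\eps_0(n,b)>0$ with the following property. Let $\xi\ne0$ and $\theta_i=\theta_i'+\eps\omega$, where $0<\eps\le\eps_0$, $\theta_i'\xi=0$, and $b^{-1}\omega\le\theta_i'\le b\omega$ on the $\omega$-orthogonal complement of $\xi$. Then, in degrees at most $w$, the operators $\iota_\xi$ and $\bar\iota_\xi$ have norm at most $c_n\,\omega(\xi,\xi)^{1/2}$.
\end{lemma}

\begin{proof}
We may assume that $\omega=I$ and $\xi=e_1$. Let $|\cdot|_0$ be the Euclidean norm of $\E$. Constants in $O(\cdot)$ may depend on $b$.

For $\eps=0$, the algebra $\E_\Omega$ is the tensor product of the exterior algebra on $dz_1,d\bar z_1$ with the algebra of Timorin's theorem in the other $n-1$ variables. So the Lefschetz property persists, and in degrees $j<w$ the map $\omega^{w-j}\Omega$ is still injective on $\E$. By compactness its inverse is $O(1)$ for small $\eps$. Consequently, the projections of the Lefschetz decomposition are $O(1)$ in degrees at most $w$. In degree $w$ the inverse of $\Omega$ is $O(1/\eps)$, since the $\theta_i$ are comparable to $\operatorname{diag}(\eps,1,\dots,1)$. The Gram matrix of $\langle\cdot,\cdot\rangle$ is the matrix of the pairing $\alpha\bar\beta\omega^{w-j}\Omega$ times an operator that acts by nonzero constants on the Lefschetz components of each type. Therefore
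\[
|\alpha|_0=O(1)\,|\alpha|\ \text{ in degrees }j<w,\qquad|\alpha|_0=O(\eps^{-1/2})\,|\alpha|\ \text{ in degree }w .
\]
Let $\gamma=\iota_\xi\omega=i\,d\bar z_1$, so that $\iota_\xi\theta_i=\eps\gamma$. For primitive $\pi$ of degree $j\le w$, we contract the equation $\pi\omega^{w-j+1}\Omega=0$ and get
\[
(\iota_\xi\pi)\,\omega^{w-j+1}\Omega=\pm\gamma\pi\Big((w-j+1)\,\omega^{w-j}\Omega+\eps\,\omega^{w-j+1}\sum_i\prod_{l\ne i}\theta_l\Big).
\]
Multiply by a form $\beta$ of degree $j-1$. By Lemma \ref{lem:Y} and the bounds above, the right side has absolute value at most $(c_n+O(\eps^{1/2}))|\pi||\beta|$. Hence $|\iota_\xi\pi|\le c_n'|\pi|$ for small $\eps$. The formula $\iota_\xi(\omega^l\pi)=l\gamma\omega^{l-1}\pi+\omega^l\iota_\xi\pi$ completes the proof.
\end{proof}

\section{Harmonic forms}\label{sec:3}

Let $\F$ be the space of positively $1$-homogeneous functions that are smooth on $\R^n\setminus\{0\}$. A regular body is identified with its support function in $\F$.

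\begin{definition}
A \emph{potential} of $f\in\F$ is a smooth function $G$ on $\R^n$ such that $G-f=O(\log(2+|p|))$ and $\pm\nabla^2G\le c\,g_0$ for some $c$. It is \emph{positive} if $\nabla^2G\asymp g_0$.

We denote by $H^j$ the space of classes of real closed forms of type $(j,j)$ in $L^2(g_0)$, modulo the closure of $dC_c^\infty$.
\end{definition}

Every $f\in\F$ has a potential, obtained by cutting it off near $0$. For regular $K$ and $\rho>0$, the function $\rho F_K(p/\rho)$ is a positive potential of $K$, by Lemma \ref{lem:F}.

Let $\bC=(C_1,\dots,C_m)$ and $L$ be regular, and let $w=n-m$. Choose positive potentials, with Hessians $\theta_1,\dots,\theta_m$ and $\omega$. In degrees at most $w$, the $L^2$ norm on sections of $\E_\Omega$ is equivalent to that of $L^2(g_0)$. The metric $\omega$ is complete, and the symmetric first order operator $d+d^*$ has bounded symbol by Lemma \ref{lem:Y}(c). By Chernoff's theorem \cite{Che}, which does not require ellipticity, $d+d^*$ and $\Delta$ are essentially self-adjoint on $C_c^\infty$.

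It follows that the $L^2$ solutions of $\Delta\alpha=0$, the \emph{harmonic} sections of $\E_\Omega$, are those with $d\alpha=d^*\alpha=0$. The orthogonal projection $\Pi$ onto them, like all spectral projections of $\Delta$, is real, preserves types, and commutes with $\omega$ and $\Lambda$. For closed $\alpha$, the difference $\alpha-\Pi\alpha$ lies in the closure of $dC_c^\infty$. Thus $\Pi v$ is defined for $v\in H^j$, and we call the seminorm
\[
\|v\|_{\bC;L}=\|\Pi v\|
\]
the \emph{Hodge norm}. For $m=0$ we write $\|v\|_L$. In this case $\Pi$ identifies $H^j$ with the real harmonic $(j,j)$-forms, and the star operator shows that the pairing $\int uv$ identifies $H^{n-j}$ with the dual of $H^j$. Clearly $H^0=\R$.

\begin{lemma}
Let $G$ be a potential of $f\in\F$. The map $H^j\to H^{j+1}$ given by multiplication with $\nabla^2G$ depends only on $f$. If it is written as $v\mapsto fv$, then $\int K_1\cdots K_n=\V(K_1,\dots,K_n)$ for regular bodies.
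\end{lemma}

\begin{proof}
Let $G$ be a potential of $0$, and let $\alpha,\beta$ be harmonic for $m=0$, of types $(j,j)$ and $(n-j-1,n-j-1)$. Choose a cutoff function $\chi$ with $\chi=1$ for $|p|\le R$, $\chi=0$ for $|p|\ge R^2$, and $\pm\nabla^2\chi\le cg_0/\log R$. Then
\[
\Big|\int\chi\,(\nabla^2G)\,\alpha\beta\Big|=\Big|\int G\,(\nabla^2\chi)\,\alpha\beta\Big|\le c\int_{|p|\ge R}|\alpha||\beta|\to0\qquad(R\to\infty).
\]
This proves the first claim. The second follows by polarization from $\int\det\nabla^2F_K=\operatorname{vol}K$, which holds because $\nabla F_K$ is a diffeomorphism onto the interior of $K$.
\end{proof}

From the construction we have, for $u,v$ of degrees adding up to $w$,
\begin{equation}\label{eq:pair}
\int uv\,\bC=\int(\Pi u)(\Pi v)\,\Omega,\qquad\Big|\int uv\,\bC\Big|\le\|u\|_{\bC;L}\|v\|_{\bC;L}.
\end{equation}
Moreover, $\Pi(fv)=\Pi\big((\nabla^2G)\,\Pi v\big)$ and $\Pi(Lv)=\omega\,\Pi v$ for all $v$.

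\begin{proposition}\label{prop:hodge}
Let $2a\le w$. Then $\bC L^{w-2a}\colon H^a\to H^{n-a}$ is bijective, and $(-1)^a\int\pi^2\bC L^{w-2a}\ge0$ whenever $\pi\in H^a$ satisfies $\pi\bC L^{w-2a+1}=0$.

For $v\in H^j$, $j\le w$, there are unique such classes $\pi_a\in H^a$, $0\le a\le\min(j,w-j)$, with $\bC v=\bC\sum_aL^{j-a}\pi_a$, and
\begin{equation}\label{eq:norm}
\|v\|^2_{\bC;L}=\sum_a\frac{(j-a)!}{(w-j-a)!}\,P_a,\qquad P_a=(-1)^a\int\pi_a^2\,\bC L^{w-2a}.
\end{equation}
In particular, the Hodge norm does not depend on the potentials.
\end{proposition}

\begin{proof}
The complexes $\E$ and $\E_\Omega$ agree up to degree $w$. So for $2j\le w$ the form $\Pi v$ represents $v$, and $\|\Pi v\|$ is an equivalent norm on $H^j$. For $2j<w$, every real harmonic $(j,j)$-section is closed as a form, and hence is of the type $\Pi v$.

Let $2j\le w$. The Lefschetz components of $\Pi v$ are harmonic. Those of type $(a,a)$ with $a<j$ come from $H^a$, and then by subtraction the remaining one comes from $H^j$. This gives a decomposition $v=\sum_aL^{j-a}\pi_a$ with $\Pi\pi_a$ pointwise primitive. By \eqref{eq:pair} it is orthogonal for the bilinear form $\int uv\,\bC L^{w-2j}$. On the $a$th summand this form is $(-1)^a$ times a positive multiple of the scalar product. Hence it identifies $H^j$ with its dual $H^{n-j}$. All assertions for $2j\le w$ follow.

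Let $2j>w$. Then $*\Pi v=\Pi u$ for some $u\in H^{w-j}$, so that $\|\Pi v\|^2=\int uv\,\bC$. Thus $\Pi v$ depends only on $\bC v$, and we may replace $v$ by $L^{2j-w}y$ with $y\in H^{w-j}$. Decomposing $y$ gives \eqref{eq:norm}.
\end{proof}

For regular bodies, this gives another proof of the inequality from \cite{BKW}. To go further we need the following uniform estimates.

\begin{lemma}\label{lem:est}
Let $v\in H^j$, and let all bodies be regular.
\begin{enumerate}[{\rm (a)}]
\item If $\sigma$ is the Hessian of a potential of $f\in\F$, then $\frac{d}{ds}\big|_{0}\|v\|^2_{\bC;L+sf}=-(Y_\sigma\Pi v,\Pi v)$.
\item If $K\preceq L$, then $\|Kv\|_{\bC;L}\le n\|v\|_{\bC;L}$, and the derivative in {\rm (a)} for $f=K$ has absolute value at most $n\|v\|^2_{\bC;L}$.
\item If $M\preceq N$ and $L_1,\dots,L_{w-2j}\in\{N+sM:0\le s\le t\}$, then
\[
\|v\|_{\bC;N}\le c(n,t)\,\|L_1\cdots L_{w-2j}\,v\|_{\bC;N}.
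\]
\end{enumerate}
\end{lemma}

\begin{proof}
The squared Hodge norm is the minimum of the squared $L^2$ norm over an affine space that does not depend on $s$. So (a) follows from Lemma \ref{lem:Y}(a). In (b), write $L=K+K'$, use the potential $F_K+F_{K'}$, and apply Lemma \ref{lem:Y}(b).

For (c), let $\bC'$ be any regular tuple, of length $n-w'$. By (b) we have $\|\cdot\|_{\bC';L_i}\asymp\|\cdot\|_{\bC';N}$. By \eqref{eq:norm} we have $\|u\|_{\bC',L_i;L_i}\asymp\|L_iu\|_{\bC';L_i}$, and both are comparable to $\|u\|_{\bC';L_i}$ if $2\deg u<w'$. All constants depend only on $n$ and $t$. Iteration gives
\[
\|L_1\cdots L_{w-2j}\,v\|_{\bC;N}\asymp\|v\|_{\bC,L_1,\dots,L_{w-2j};N}\asymp\|v\|_{\bC;N}.\qedhere
\]
\end{proof}

\section{Approximation}\label{sec:4}

Let $K_1=B,K_2,\dots,K_r$ be arbitrary convex bodies, $r\ge2$. We choose regular bodies $K_i^\nu\to K_i$ with $K_1^\nu=B$, and put
\[
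N=K_1+\dots+K_r,\qquad N^\nu=K_1^\nu+\dots+K_r^\nu .
\]
A polynomial $z$ of degree $j$ in the $K_i$ then defines classes $z^\nu\in H^j$.

\begin{proposition}\label{prop:approx}
If $z\equiv0$, then $\|z^\nu\|_{N^\nu}\to0$.
\end{proposition}

\begin{proof}
The spaces $H^0$ and $H^n$ are one-dimensional, so we may assume that $1\le j\le n-1$. Write $F_i=F_{K_i^\nu}$ and $h_i=h_{K_i^\nu}$. Let $z(F)$ and $z(h)$ be the forms obtained from $z$ by substituting $\nabla^2F_i$ and $\nabla^2h_i$. We use $F=\sum F_i$ and $\omega=\nabla^2F$. Constants do not depend on $\nu$.

We will use the following standard bound. For convex functions $u_1,\dots,u_n$ on a ball, the integral of $\nabla^2u_1\cdots\nabla^2u_n$ over the concentric ball of half the radius is at most a constant times the product of their oscillations. To see this, normalize the oscillations and consider the gradient image of $\sum u_i$. Together with homogeneity, it shows that $z(h)$ is bounded in $L^1_{\rm loc}(\R^n)$.

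\emph{Step 1: $z(h)\to0$ weakly as $\nu\to\infty$.} The values of $z(h)$ lie in the span of products of $j$ real symmetric matrices of rank one. The Euclidean star operator maps this span onto the corresponding one in degree $n-j$. So it suffices to multiply $z(h)$ by a product of $n-j$ constant matrices of rank one. Up to a factor, the result is obtained from $z$ by taking mixed discriminants of the restrictions of the $\nabla^2h_i$ to a $j$-dimensional subspace $U$.

Let $A$ be a translate of $U$ with $0\notin A$, and let $E$ be its linear span. For regular $K$, the measure on $A$ with density $\det\nabla^2(h_K|_A)$ corresponds, under central projection, to the surface area measure of the projection $K|E$ multiplied by a fixed linear function. Indeed, both give the volume of the projection to $U$ of a piece of the boundary of $K|E$. By polarization the same holds for mixed measures. Test the relation $z\equiv0$ against segments spanning $E^\perp$ and one arbitrary body. By \cite[Thm.~5.3.1]{Sch}, the combination of mixed area measures of the $K_i|E$ given by $z$ vanishes. Weak continuity of mixed area measures now gives the claim on each $A$, and dominated convergence gives it on $\R^n$.

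\emph{Step 2.} The gradient of $F$ is a diffeomorphism onto the interior of $N^\nu$, and $\langle\nabla F(p),p\rangle\ge F(p)\ge h_{N^\nu}(p)-c\log(2+|p|)$. For large $R$, it therefore maps $\{|p|\ge R/2\}$ into a boundary layer of width $c\log R/R$. Hence
\begin{equation}\label{eq:vol}
\int_{|p|\ge R/2}\omega^n\le c\,\frac{\log R}{R}.
\end{equation}
Choose a harmonic form $\beta$ of norm $1$ with $\|z^\nu\|_{N^\nu}=\int z(F)\beta$. Let $\chi$ be a cutoff function with $\chi=1$ for $|p|\le R$, $\chi=0$ for $|p|\ge2R$, and $\pm\nabla^2\chi\le cR^{-2}I$. Then $\pm\nabla^2\chi\le c\,\omega$ by Lemma \ref{lem:F}(d), applied to $B$. We split
\[
\int z(F)\beta=\int(1-\chi)\,z(F)\beta+\int\chi\,z(h)\beta+\int\chi\,\big(z(F)-z(h)\big)\beta .
\]
The form $z(F)$ is bounded with respect to $\omega$, so the first term is at most $c(\log R/R)^{1/2}$. On a fixed ball, the forms $\beta$ are bounded in $C^1$ by elliptic estimates. By Step 1, the second term tends to $0$ for fixed $R$.

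We expand the third term as a telescoping sum and integrate by parts. The origin contributes nothing, since $j\le n-1$. We obtain a fixed linear combination of integrals
\[
\int(F_i-h_i)\,(\nabla^2\chi)\,T\beta ,
\]
where $T$ is a product of $j-1$ of the Hessians $\nabla^2F_l$ and $\nabla^2h_l$. Cover the shell $R\le|p|\le2R$ by $\omega$-balls of a small fixed radius, such that the balls of ten times that radius have bounded overlap and lie in $R/2\le|p|\le4R$. On each of them we use the coordinates of bounded geometry. Up to affine functions, $F_l$ is then $O(1)$, and $h_l$ is $O(\log R)$ by Lemma \ref{lem:F}(a). So the positive form $T$ has mass $O((\log R)^{j-1})$ on the small ball. By elliptic estimates, the supremum of $\beta$ there is bounded by its $L^2$ mean over the large ball. Summing, and using the Cauchy--Schwarz inequality and \eqref{eq:vol}, we bound the third term by $c(\log R)^{j+1/2}R^{-1/2}$.

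Now let $\nu\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Descent}\label{sec:5}

Proposition \ref{prop:approx} controls $x\,\bC M$ in an unmixed norm. What we need is control of $xM$ in a norm relative to $\bC$. The next lemma provides this, and it will be used again in Section \ref{sec:6}.

\begin{lemma}[Monotonicity lemma]\label{lem:mono}
Let $\bC^\nu$ be regular $m$-tuples, let $M^\nu\preceq N^\nu$ be regular bodies, and let $v^\nu\in H^j$ with $j\le w=n-m$. Suppose that $\|v^\nu\|_{\bC^\nu;N^\nu}$ is bounded and $\|M^\nu v^\nu\|_{\bC^\nu;N^\nu}\to0$. Then, for every $t\ge0$,
\begin{align}
\limsup_\nu\|v^\nu\|_{\bC^\nu;N^\nu+tM^\nu}&\le\limsup_\nu\|v^\nu\|_{\bC^\nu;N^\nu},\label{eq:m1}\\
\limsup_\nu\|v^\nu\|_{\bC^\nu,N^\nu+tM^\nu;N^\nu}&\le\limsup_\nu\|v^\nu\|_{\bC^\nu,N^\nu;N^\nu}\qquad\text{if }j<w.\label{eq:m2}
\end{align}
\end{lemma}

\begin{proof}
It suffices to prove the inequalities for limits along a free ultrafilter. Let $G^a$ be the normed space of sequences in $H^a$ that are bounded for $\|\cdot\|_{\bC^\nu;N^\nu}$, modulo those whose norms have limit $0$. By Lemma \ref{lem:est}(b), the bodies define bounded commuting operators $M,N$ of degree one. They are symmetric for the pairing $[u,y]=\lim\int u^\nu y^\nu\bC^\nu$ of $G^a$ with $G^{w-a}$. Put $L_s=N+sM$ for $s\ge0$. If $Q$ is a product of $w-2a$ such operators, then
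\begin{enumerate}[(i)]
\item $Q\colon G^a\to G^{w-a}$ is bijective, and $Q^{-1}$ is bounded locally uniformly in the parameters;
\item $(-1)^a[y,Qy]\ge0$ whenever $y\in G^a$ and $L_sQy=0$.
\end{enumerate}
Here (i) follows from Proposition \ref{prop:hodge} and Lemma \ref{lem:est}(c). For (ii), write $y^\nu=\pi^\nu+L_s^\nu u^\nu$ with $\pi^\nu$ primitive. By (i) in degree $a-1$, the sequence $u^\nu$ is null, and Proposition \ref{prop:hodge} applies to $\pi^\nu$.

For $q\in G^{w-a}$ with $Mq=0$ and $2a\le w$, put
\[
\Phi_q(s_1,\dots,s_{w-2a})=(-1)^a\big[q,(L_{s_1}\cdots L_{s_{w-2a}})^{-1}q\big].
\]
We show by induction on $a$ that this symmetric function is nonincreasing in each variable. Let $Q=L_{s_2}\cdots L_{s_{w-2a}}$ and $y=(L_{s_1}Q)^{-1}q$. The derivative with respect to $s_1$ is $-(-1)^a[y,MQy]$. So it suffices to show that the affine function $t\mapsto(-1)^a[y,L_tQy]$ is bounded from below on $[0,\infty)$. For $a=0$ this follows from (ii). For $a\ge1$, let
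\[
q'=Nq=L_tq,\qquad u=(L_tL_{s_1}^2Q)^{-1}q',\qquad\pi=y-L_{s_1}u .
\]
Then $L_{s_1}L_tQ\pi=0$, and (ii) gives
\[
0\le(-1)^a[\pi,L_tQ\pi]=(-1)^a[y,L_tQy]+\Phi_{q'}(t,s_1,s_1,s_2,\dots,s_{w-2a}).
\]
By the induction hypothesis, the last term is at most its value at $t=0$. This proves the claim.

Now let $v\in G^j$ be the given sequence, so that $Mv=0$. Let $P_a$ be the limits of the numbers in \eqref{eq:norm}, for the norm on the left of \eqref{eq:m1} or \eqref{eq:m2}. Let $\Phi_a$ be the value of $\Phi_q$ for $q=N^{w-j-a}v$, taken at $(t,\dots,t)$ in the first case and at $(t,0,\dots,0)$ in the second. In $q$, any factor $N$ may be replaced by $L_t$. Inserting the Lefschetz decomposition of $v$, we find $\Phi_a=\sum_{b\le a}(-1)^{a-b}P_b$. Thus $P_a=\Phi_a+\Phi_{a-1}$, with $\Phi_{-1}=0$, and each $P_a$ is nonincreasing in $t$.
\end{proof}

We return to the notation of Section \ref{sec:4}.

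\begin{proposition}\label{prop:descent}
Let $C_1,\dots,C_m$ be among the $K_i$, and let $z$ be a polynomial in the $K_i$ of degree at most $n-m$ with $z\,\bC\equiv0$. Then there are regular tuples $\widetilde\bC^\nu\to\bC$ such that $\|z^\nu\|_{\widetilde\bC^\nu;N^\nu}\to0$.
\end{proposition}

\begin{proof}
By induction on $l$ we construct regular bodies $\widetilde C_l^\nu\to C_l$ with
\[
\|z^\nu C_{l+1}^\nu\cdots C_m^\nu\|_{\widetilde C_1^\nu,\dots,\widetilde C_l^\nu;N^\nu}\to0 .
\]
The case $l=0$ is Proposition \ref{prop:approx}. For the step from $l-1$ to $l$, apply \eqref{eq:m2} with $M^\nu=C_l^\nu$ to $v^\nu=z^\nu C_{l+1}^\nu\cdots C_m^\nu$. These classes are bounded by Lemma \ref{lem:est}(b). By \eqref{eq:norm}, the squared norm is homogeneous of degree one in each entry of the tuple. Hence
\[
\limsup_\nu\|v^\nu\|^2_{\widetilde C_1^\nu,\dots,\widetilde C_{l-1}^\nu,\,C_l^\nu+N^\nu/t;\,N^\nu}\le c/t\qquad\text{for all }t>0 .
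\]
We put $\widetilde C_l^\nu=C_l^\nu+N^\nu/t_\nu$, where $t_\nu\to\infty$ sufficiently slowly.
\end{proof}

\section{Localization}\label{sec:6}

We first show what goes wrong at a large normal cone. The example is a local version of the one in \cite{vH}.

\begin{example}[A normal cone of dimension four]\label{ex:four}
Suppose that a normal cone of $M$ contains four linearly independent vectors, and let $E$ be their span. Then $h_{M|E}$ is linear on an open cone $U\subset E$. Let $\bC$ consist of $n-4$ segments spanning $E^\perp$. By \cite[Thm.~5.3.1]{Sch}, mixed volumes containing $\bC$ are a fixed positive multiple of the mixed volumes $\V_E$ of the projections to $E$.

Let $f\ne0$ be a smooth function on the unit sphere of $E$, supported in a small cap inside $U$. It is a difference of support functions, so $x=f\,B_E$ is a polynomial of degree $2$, where $B_E=B\cap E$. Mixed area measures are locally determined \cite[Sect.~2]{HR2}. Hence $\Su_E(B_E,M|E,Z)$ vanishes on $U$ for every $Z$, and $x\,\bC M\equiv0$. But
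\[
\V_E(f,f,B_E,B_E)=\frac14\int\Big(f^2-\frac13|\nabla f|^2\Big)<0
\]
if the cap is small enough. So (HR) fails.
\end{example}

For the rest of this section, let $M$ have interior points and normal cones of dimension at most $3$. Let $x$ have degree $k$, and let $x\,\bC M\equiv0$. We assume that $\V(B^{2k}\bC)>0$, since otherwise $\bC\equiv0$ and there is nothing to prove.

Let the list $K_1=B,\dots,K_{r-1}$ contain $M$, the $C_i$ and the bodies occurring in $x$, and let $N_0$ be its sum. We append a regular body $K_r=K_r^\nu=D$, so that $N=N_0+D$. Proposition \ref{prop:descent}, applied to $z=xM$, yields tuples $\widetilde\bC^\nu$. We abbreviate
\[
L=N^\nu+tM^\nu,\qquad\|\cdot\|_t=\|\cdot\|_{\widetilde\bC^\nu;L}.
\]
Now $w=2k$, and $\|M^\nu x^\nu\|_t\to0$ for each $t$, by Lemma \ref{lem:est}(b). From \eqref{eq:m1}, Lemma \ref{lem:est}(b) and the case $j=1$ of \eqref{eq:norm} we obtain, for all $t\ge0$,
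\begin{equation}\label{eq:fx}
\limsup_\nu\|x^\nu\|_t\le c_x\V(N^{2k}\bC)^{1/2},\qquad\limsup_\nu\|f^\nu x^\nu\|_t\le c_x\,E(f),
\end{equation}
where $c_x$ depends only on $n$ and the coefficients of $x$, and
\[
E(f)^2=\big|\V(f^2N^{2k-2}\bC)\big|+\frac{\V(fN^{2k-1}\bC)^2}{\V(N^{2k}\bC)}.
\]
Here either $f^\nu=f$ is a fixed element of $\F$, or $f=N_0-D$ and $f^\nu=N_0^\nu-D$.

The functions $\varphi_\nu(t)=\|Dx^\nu\|_t^2$ are bounded at $0$ and satisfy $|\varphi_\nu'|\le n\varphi_\nu$. After passing to a subsequence, they converge locally uniformly to a function $\varphi$, which is bounded by \eqref{eq:fx}. Our goal is the following.

\begin{proposition}\label{prop:loc}
$\liminf_{t\to\infty}\varphi(t)=0$.
\end{proposition}

The proof exploits the freedom in the choice of potentials. In this section, constants $c$ may depend on $x$ and on the bodies $K_i$, including $D$, but not on $\nu$ or on the parameters introduced below. For $t\ge1$, $0<\delta\le\frac12$ and $0<\rho\le1$, let $F=\sum_iF_{K_i^\nu}-\delta F_B$ and
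\[
\sigma=\frac1{\delta t}(\nabla^2F)\Big(\frac p{\delta t}\Big),\qquad
\omega=\sigma+t\,\nabla^2F_{M^\nu}+\frac\delta\rho(\nabla^2F_B)\Big(\frac p\rho\Big).
\]
These are Hessians of positive potentials of $N^\nu-\delta B$ and of $L$. Lemma \ref{lem:F} gives
\begin{equation}\label{eq:omega}
\begin{gathered}
\sigma\le\frac{c}{\delta t}I,\qquad\sigma(p,p)\le c\,\delta t,\qquad\omega(p,p)\le ct,\\
\omega\ge t\,\nabla^2F_{M^\nu}\ge\frac{t}{c\,(1+|p|)^2}I,\qquad\tau\le c\,\omega\ \text{ for }|p|\ge1 .
\end{gathered}
\end{equation}
The last bound follows from the preceding one if $|p|\le t$, and from the contribution of $B$ to $\sigma$ if $|p|\ge t$.

The next lemma rests on a spectral gap. The argument is a quantitative form of the principle that a suitable vector field forces cohomology to be of type $(j,j)$; compare \cite{CL}.

\begin{lemma}[Cutting harmonic forms]\label{lem:gap}
Given $\nu,t,\delta$, one can choose $\rho$ and positive potentials of the $\widetilde C_i^\nu$ such that
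\[
\|(1-\Pi)(\chi\alpha)\|\le c\sqrt t\,\sup|d\chi|_\omega\,\|\alpha\|
\]
for all harmonic $\alpha$ of type $(k+1,k+1)$ and all bounded smooth real functions $\chi$.
\end{lemma}

\begin{proof}
For small $\eps>0$ write $\widetilde C_i^\nu=C_i'+\eps L$ with $C_i'$ regular. Let $G_i$ be a smooth convex function that equals $h_{C_i'}$ for $|p|\ge1$. Let $\theta_i'$ be the Hessian of $\rho G_i(p/\rho)$, and put $\theta_i=\theta_i'+\eps\omega$. We claim that, for suitable $\eps$ and $\rho$, the contractions $\iota=\iota_p$ and $\bar\iota=\bar\iota_p$ have norm at most $c\sqrt t$ at every point $p$, in degrees at most $w$.

For $|p|\ge\rho$, Lemma \ref{lem:F}(e) gives $b^{-1}\tau\le\omega\le b|p|^{-1}I$, where $b$ depends on $\nu,t,\delta$ but not on $\eps,\rho$. On the $\omega$-orthogonal complement of $p$, the form $\omega$ equals the quotient form on $\R^n/\R p$, so it is comparable to $\tau$ there. Also $\theta_i'\asymp\tau$ and $\theta_i'p=0$. For small $\eps$ the claim therefore follows from Lemma \ref{lem:iota} and \eqref{eq:omega}. Fix such an $\eps$. For $|p|\le\rho$, the forms $\omega$ and $\theta_i$ are comparable to $\rho^{-1}I$, with constants independent of $\rho$. So the contractions have norm $O(\sqrt\rho)$ there, and the claim holds for small $\rho$.

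On forms of type $(a,a')$ one computes
\[
\partial\iota+\iota\partial=\sum_jp_j\frac{\partial}{\partial p_j}+a,\qquad\db\bar\iota+\bar\iota\db=\sum_jp_j\frac{\partial}{\partial p_j}+a' .
\]
Apply the difference to $\beta\in C_c^\infty$ of degree $a+a'<w$, and take the scalar product with $\beta$. This gives
\[
|a-a'|\,\|\beta\|\le c\sqrt t\,\big(\|\partial\beta\|+\|\partial^*\beta\|+\|\db\beta\|+\|\db^*\beta\|\big)\le c'\sqrt t\,(\Delta\beta,\beta)^{1/2}.
\]
Hence $\Delta\ge\kappa/t$ on these types if $a\ne a'$, with a constant $\kappa>0$.

Let $\beta$ be of type $(k-1,k-1)$ and lie in the spectral subspace of $\Delta$ for the interval $(0,\kappa/t)$. Then $(d+d^*)\beta$ lies in the same subspace and has only components of the types just considered. So it vanishes, and $\beta=0$. Multiplication by $\omega^2$ transfers this gap to type $(k+1,k+1)$. Thus $\|(1-\Pi)(\chi\alpha)\|\le c\sqrt t\,\|(d+d^*)(\chi\alpha)\|$, and Lemma \ref{lem:Y}(c) finishes the proof.
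\end{proof}

We keep these potentials. For $f\in\F$, let $\sigma_f$ be the Hessian of the product of $f$ with a fixed smooth function that vanishes near $0$ and equals $1$ for $|p|\ge1$. If $f$ stays bounded in $C^2$ on the unit sphere, then by \eqref{eq:omega}
\begin{equation}\label{eq:sigmaf}
\pm\sigma_f\le\frac ct\,\omega\ \text{ for }|p|\le1,\qquad\pm\sigma_f\le c\,\tau\le c'\omega\ \text{ for }|p|\ge1 .
\end{equation}
Put
\[
X=\Pi x^\nu,\qquad\alpha=\Pi(Dx^\nu)=\Pi(\sigma_DX).
\]
For fixed $t$ and large $\nu$, both have norm at most $c$, by \eqref{eq:fx}. The next lemma says that $\alpha$ lives where $|p|$ is at most of order $t$.

\begin{lemma}[Tail estimate]\label{lem:tail}
Let $R\ge4$, $t$ and $\delta$ be fixed. For all large $\nu$,
\[
\int_{|p|\ge Rt}|\alpha|^2\le\frac c{\log R}.
\]
\end{lemma}

\begin{proof}
Let $\lambda=R^{1/8}$ and $u=p/|p|$, and write $\xi^\top$ for the projection of $\xi$ to $u^\perp$. There are finitely many vectors $\xi$ and smooth functions $g_\xi$ such that $|p|\nabla^2h_D=\sum_\xi g_\xi(u)\,\xi^\top\otimes\xi^\top$. Let $(f_l,\chi_l)$ run through the pairs
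\[
\big(\lambda^{-2}|p|\cos(\lambda\langle\xi,u\rangle),\ -g_\xi(u)\cos(\lambda\langle\xi,u\rangle)\big)
\]
and the same pairs with sine in place of cosine. The $f_l$ are bounded in $C^2$ on the sphere, and
\[
\pm\Big(\sigma_D-\sum_l\chi_l\sigma_{f_l}\Big)\le\frac c\lambda\,\tau\qquad\text{for }|p|\ge1 .
\]
On the sphere $|f_l|\le\lambda^{-2}$, and $f_l$ is a difference of support functions of bounded bodies. Hence $E(f_l)\le c/\lambda$. By \eqref{eq:fx}, we get $\|\Pi(\sigma_{f_l}X)\|\le c/\lambda$ for large $\nu$.

Choose $0\le\psi\le1$ with $\psi=0$ for $|p|\le\sqrt R\,t$, $\psi=1$ for $|p|\ge Rt$, and $|\nabla\psi|\le c/(|p|\log R)$. We have $d\chi_l\otimes d\chi_l\le c\lambda^2|p|^{-1}\tau$. So \eqref{eq:omega} gives
\[
\sqrt t\,|d\psi|_\omega\le\frac c{\log R},\qquad\sqrt t\,|d(\psi\chi_l)|_\omega\le\frac c{\log R}+\frac{c\lambda}{R^{1/4}}\le\frac{c'}{\log R}.
\]
Let $\approx$ denote equality up to $c/\log R$. Using Lemma \ref{lem:gap} twice, we obtain
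\begin{align*}
(\psi\alpha,\alpha)&=(\Pi(\psi\alpha),\sigma_DX)\approx(\psi\alpha,\sigma_DX)\approx\sum_l(\psi\chi_l\alpha,\sigma_{f_l}X)\\
&\approx\sum_l\big(\psi\chi_l\alpha,\Pi(\sigma_{f_l}X)\big)\approx0 .\qedhere
\end{align*}
\end{proof}

By \eqref{eq:omega} there is a constant $c_0>0$ such that, for every $R\ge4$,
\[
\hat\sigma=\sigma+\frac{c_0}R\,\mathbf 1_{\{1\le|p|\le Rt\}}\,\tau\le\omega .
\]
In the region where $\alpha$ lives, this form is negligible against $\omega$ in all but two directions.

\begin{lemma}[Trace estimate]\label{lem:trace}
Let $R'\ge R$ and $\delta$ be fixed. For every sufficiently large $t$, and then for all large $\nu$,
\[
\tr_\omega\hat\sigma\le2+c\,\delta\qquad\text{for }|p|\le R't .
\]
\end{lemma}

\begin{proof}
For $|p|\le\sqrt t$, the trace tends to $0$ as $t\to\infty$, by \eqref{eq:omega}. Let $\sqrt t\le|p|\le R't$ and $u=p/|p|$. Put $A=|p|^2\hat\sigma/t$ and $G=|p|^2\nabla^2F_{M^\nu}(p)$, so that $|p|^2\omega/t\ge G$. We have
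\[
A\le bI,\qquad A(u,u)\le c\,\delta,\qquad G\ge I/c,\qquad G(u,u)\le n,
\]
where $b$ depends on $R'$ and $\delta$ but not on $t$. Let $W$ be spanned by the eigenvectors of $G$ for all but the three smallest eigenvalues, and let $\Gamma\ge\max(2n,b/\delta)$. For fixed $t$, the Hessians of $F_{M^\nu}$ converge to that of $F_M$ uniformly on $|p|\le R't$. By Lemma \ref{lem:cones}, we therefore have $G\ge\Gamma I$ on $W$ if $t$, and then $\nu$, are large.

The projection $u_W$ of $u$ to $W$ satisfies $|u_W|^2\le n/\Gamma\le\frac12$. For $\xi=\eta+su$ with $\eta\in W$, it follows that
\[
G(\xi,\xi)\ge\Gamma|\eta+su_W|^2+s^2/c .
\]
Hence $s^2\le c\,G(\xi,\xi)$ and $|\eta|^2\le c\,G(\xi,\xi)/\Gamma$, so that $A(\xi,\xi)\le c\,\delta\,G(\xi,\xi)$. Thus $\hat\sigma\le c\,\delta\,\omega$ on the subspace $W+\R u$, which has codimension at most two. Since $\hat\sigma\le\omega$, the min-max principle gives the assertion.
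\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
By \eqref{eq:norm}, the squared Hodge norm in degree $k+1$ is homogeneous of degree $-2$ in $L$. So the derivative of $\|Dx^\nu\|_t^2$ in direction $N^\nu=L-tM^\nu$ is $-2\varphi_\nu-t\varphi_\nu'$. Since $\sigma$ belongs to $N^\nu-\delta B$, Lemmas \ref{lem:est} and \ref{lem:Y}(b) give
\begin{equation}\label{eq:key}
2\varphi_\nu+t\varphi_\nu'-n\delta\varphi_\nu\le(Y_\sigma\alpha,\alpha)\le\int(\tr_\omega\sigma)\,|\alpha|^2 .
\end{equation}
Fix $R\ge4$, and put $\delta=R^{-2}$ and $R'=e^{1/\delta}$. Let $t\ge T(R)\ge R$ be large, let $\nu$ be large depending on $t$, and let
\[
J=\int_{1\le|p|\le Rt}(\tr_\omega\tau)\,|\alpha|^2 .
\]
We use Lemma \ref{lem:trace} for $|p|\le R't$. For $|p|\ge R't$ we use $\tr_\omega\hat\sigma\le n$ and Lemma \ref{lem:tail}. This gives
\[
\int(\tr_\omega\sigma)\,|\alpha|^2+\frac{c_0}R\,J=\int(\tr_\omega\hat\sigma)\,|\alpha|^2\le2\varphi_\nu+c\,\delta .
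\]
When this is combined with \eqref{eq:key}, the terms $2\varphi_\nu$ cancel, and
\[
J\le\frac R{c_0}\big(c\,\delta-t\varphi_\nu'\big).
\]
On the other hand, $\varphi_\nu=(\alpha,\sigma_DX)$. By \eqref{eq:sigmaf}, Lemma \ref{lem:Y}(b) and Lemma \ref{lem:tail},
\[
\varphi_\nu^2\le c\Big(\frac1{t^2}+J+\frac1{\log R}\Big).
\]
Hence there is a constant $c_1$ such that
\[
\limsup_\nu\big(\varphi_\nu(t)^2+c_1R\,t\,\varphi_\nu'(t)\big)\le\frac c{\log R}\qquad\text{for all }t\ge T=T(R).
\]
We divide by $t$ and integrate over $[T,T']$. Fatou's lemma gives
\[
\int_T^{T'}\varphi(t)^2\,\frac{dt}t\le\frac c{\log R}\log\frac{T'}T+c_1R\,\varphi(T).
\]
Letting $T'\to\infty$, we get $\liminf_{t\to\infty}\varphi(t)^2\le c/\log R$. Since $R$ was arbitrary, the proposition follows.
\end{proof}

\section{Proof of the characterization theorem}\label{sec:7}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Example \ref{ex:four} shows that (a) implies (b). Assume (b), and let $x\,\bC M\equiv0$. We use the notation of Section \ref{sec:6}.

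Let $\eta>0$. By continuity of mixed volumes, we can choose the regular body $D$ within Hausdorff distance $1$ of $N_0$, and so close to it that $c_xE(N_0-D)\le\eta$. By Proposition \ref{prop:loc} there is $t\ge1$ with $\varphi(t)\le\eta^2$. Since
\[
Lx^\nu=(N_0^\nu-D)x^\nu+2Dx^\nu+tM^\nu x^\nu,
\]
estimate \eqref{eq:fx} gives $\limsup_\nu\|Lx^\nu\|_t\le3\eta$.

Let $P_0,\dots,P_k\ge0$ be the numbers associated with $x^\nu$ in \eqref{eq:norm}. Then $\|x^\nu\|_t^2=\sum_{a\le k}P_a$ and $\|Lx^\nu\|_t^2\ge2\sum_{a<k}P_a$. Therefore
\[
(-1)^k\int(x^\nu)^2\,\widetilde\bC^\nu=\sum_{a\le k}(-1)^{k-a}P_a\ge\|x^\nu\|_t^2-\|Lx^\nu\|_t^2 .
\]
The left side is a linear combination of mixed volumes. Passing to the limit, we obtain
\begin{equation}\label{eq:final}
(-1)^k\,\V(x^2\bC)\ge\limsup_\nu\|x^\nu\|_t^2-9\eta^2 .
\end{equation}
Since $\eta$ was arbitrary, (HR) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
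If $x\,\bC\equiv0$, then $\V(x^2\bC)=0$. Conversely, suppose that $\V(x^2\bC)=0$. The body $M=M_0+\eps B$ is smooth, so the preceding proof applies. We carry it out with $M^\nu=M_0^\nu+\eps B$, where $M_0^\nu$ is regular. By \eqref{eq:final}, $\limsup_\nu\|x^\nu\|_t\le3\eta$.

Let $z=Z_1\cdots Z_k$ with regular bodies $Z_i$. There is $\gamma>0$ such that $\gamma Z_i\preceq\eps B$, and then $\gamma tZ_i\preceq L$. By Lemma \ref{lem:est}(b) and \eqref{eq:norm},
\[
\|z\|_t\le\Big(\frac n{\gamma t}\Big)^k\,\V(L^{2k}\widetilde\bC^\nu)^{1/2}\le c_z
\]
for large $\nu$, where $c_z$ does not depend on $\eta$, $D$ or $t\ge1$. Now \eqref{eq:pair} gives $|\V(xz\,\bC)|\le3\eta c_z$ for every $\eta>0$. Since regular bodies are dense, $x\,\bC\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
After multiplying by arbitrary further bodies, we may assume that $m=n-2k$. Write $C_1=C_0+\eps B$ and $\bC'=(C_2,\dots,C_m)$. For every convex body $Z$ we have $x\,Z\bC'C_1\equiv0$. By Theorem \ref{thm:main} with $M=C_1$, the Minkowski linear functional
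\[
\ell(Z)=(-1)^k\,\V(x^2Z\bC')
\]
is nonnegative. It vanishes at $C_1$, hence at its summand $\eps B$, and hence at every regular body $Z$. Theorem \ref{thm:eq} gives $x\,Z\bC'\equiv0$ for all regular $Z$, that is, $x\,\bC'\equiv0$. The last assertion follows by applying Theorem \ref{thm:eq} and cancelling the bodies $C_i$ one at a time.
\end{proof}

\begin{example}[Further equality cases]\label{ex:eq}
In $\R^4$, let $M=\conv(B\cup2B^2)$, where $B^2$ is the unit disc in the first two coordinates. Its normal cones are three-dimensional along the rim of the disc and are rays at all other boundary points. So Theorem \ref{thm:main} applies. Let $f\in\F$ be nonnegative, nonzero, and supported in directions where $h_{2B^2}>h_B$. In these directions $\Su(M,M,Z)$ vanishes for every $Z$, whereas $\Su(M,B,B)$ has positive density. Thus $x=fM$ satisfies $xM\equiv0$ and $\V(x^2)=0$, but $x\not\equiv0$.
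\end{example}

The proof also shows that large normal cones do no harm if $x$ is built from summands of $M$. This covers strongly isomorphic polytopes, whether simple or not.

\begin{proposition}
Let $M$ have interior points, and let each body occurring in $x$ be a summand of a multiple of $M$. Then {\rm (HR)} holds for every tuple $\bC$.
\end{proposition}

\begin{proof}
For suitable $\gamma>0$ we can write $M=\gamma\sum_iK_i+M_0$, where the sum extends over the bodies occurring in $x$. We approximate $M$ term by term, so that $\gamma tK_i^\nu\preceq L$. The construction of $\|\cdot\|_t$ did not use the normal cones. By Lemma \ref{lem:est}(b), $\|N^\nu x^\nu\|_t\le ct^{-k}\|N^\nu\|_t$. Since $\V(M^{2k}\bC)>0$, formula \eqref{eq:norm} gives $\|N^\nu\|_t\le ct^{k-1}$ for $t\ge1$ and large $\nu$. Hence $\limsup_\nu\|Lx^\nu\|_t\le c/t$, and we conclude as in the proof of Theorem \ref{thm:main}.
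\end{proof}

\end{document}
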